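\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}\newcommand{\D}{\mathbb{D}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cO}{\mathcal{O}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\fp}{\mathfrak{p}}\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}\newcommand{\fH}{\mathfrak{H}}\newcommand{\fQ}{\mathfrak{Q}}
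\newcommand{\fS}{\mathfrak{S}}\newcommand{\bS}{\mathbf{S}}
\newcommand{\sq}{\mathsf{q}}\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\la}{\lambda}\newcommand{\gla}{{\grave\lambda}}\newcommand{\gmu}{{\grave\mu}}
\newcommand{\pH}{{}^{p}\!H}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\comp}{comp}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\rad}{rad}

\title{Quiver Schur algebras and Jantzen filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in characteristic $0$, the Jantzen filtration of a Weyl module for a cyclotomic $q$-Schur algebra is the filtration given by the Stroppel--Webster grading. Its layers are therefore semisimple, with multiplicities given by the canonical basis of a higher level Fock space. This proves Yvonne's conjecture in all levels.

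The result holds for every real direction of deformation in the dominant chamber, rational or not. The other chambers give the same statement for other quasi-hereditary covers, including category $\cO$ of cyclotomic rational Cherednik algebras. An example of rank $2$ shows that the condition on the direction cannot be dropped. Our main tool is a local hard Lefschetz theorem for torus actions with weights of both signs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The decomposition numbers of a cyclotomic $q$-Schur algebra can be refined to polynomials in two ways. The older method deforms the parameters and records where each composition factor lies in the Jantzen filtration \cite{JM}. The newer one uses the grading constructed by Stroppel and Webster \cite{SW}. They proved that in characteristic $0$ the graded decomposition numbers are the coefficients of the canonical basis of a higher level Fock space \cite[Theorem D]{SW}. Yvonne \cite{Yv} had conjectured the same answer for the Jantzen filtration. So we ask
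\begin{center}\emph{Does the grading compute the Jantzen filtration?}\end{center}
In higher level the parameters can be moved in many directions, so we must also ask
\begin{center}\emph{For which deformations does it do so?}\end{center}
We will see that it does on a whole chamber of directions, but not for all directions.

To state the results, fix $n,\ell\geq1$, an element $q\in\C^\times$ of order $e\in\{2,3,\dots,\infty\}$ and integers $\mathbf s=(s_1,\dots,s_\ell)$. Put $Q_a=q^{s_a}$. The cyclotomic $q$-Schur algebra $\bS(n;q,Q_1,\dots,Q_\ell)$ of Dipper, James and Mathas \cite{DJM} has Weyl modules $W(\la)$ and simple modules $L(\la)$, indexed by the $\ell$-multipartitions of $n$.

A {\bf deformation} is a choice of parameters in $R=\C[[t]]$ of the form
\[\sq=q\exp(h),\qquad \sQ_a=Q_a\exp(z_a),\qquad h,z_1,\dots,z_\ell\in tR.\]
Its {\bf direction} is the vector in $\C^{\ell+1}$ formed by the coefficients of $t$ in $h,z_1,\dots,z_\ell$. The Weyl module $W_R(\la)$ over $R$ has a bilinear form. The term $J^kW(\la)$ of the {\bf Jantzen filtration} is the reduction modulo $t$ of $\{w\mid\langle w,W_R(\la)\rangle\subset t^kR\}$. Consider the following linear forms on the space of directions:
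\begin{equation}\label{walls}
kh\quad(0<k\leq n,\ q^k=1),\qquad\quad z_a-z_b+kh\quad(a<b,\ |k|<n,\ q^kQ_a=Q_b).
\end{equation}
A direction is {\bf regular} if none of them vanishes on it. The generic fibre is then semisimple, by Ariki's criterion \cite{Ar}. A {\bf chamber} is a connected component of the set of real regular directions. The {\bf dominant} chamber is the one where all the forms \eqref{walls} are positive. It contains the cone $h>0$, $z_a-z_{a+1}>(n-1)h$.

The Weyl modules are graded modules over the quiver Schur algebra, with head in degree $0$. We write $d_{\la\mu}(v)$ for their graded decomposition numbers. The underlying basic algebra is non-negatively graded, and over it we can filter a module by its parts of degree $\geq k$. Transporting this back by Morita equivalence gives the {\bf grading filtration} of $W(\la)$.

\begin{itheorem}\label{A}
Suppose that the direction of the deformation is a nonzero complex multiple of a dominant direction. Then the Jantzen filtration of every Weyl module is its grading filtration. In particular, its layers are semisimple and
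\[\sum_{k\geq0}\big[J^kW(\la)/J^{k+1}W(\la):L(\mu)\big]\,v^k=d_{\la\mu}(v).\]
If $e>2$, it is also the radical filtration.
\end{itheorem}

A Specht module, with its form, is a weight space of a Weyl module. So the Jantzen layers of Specht modules for Ariki--Koike algebras are also semisimple and given by the $d_{\la\mu}(v)$.

For $e<\infty$, Yvonne takes $\sq=x^\ell$ and $\sQ_a=x_0^{ea}x^{\ell s_a-ea}$, localized at $x=x_0=\exp(2\pi i/e\ell)$. The direction is a multiple of
\[\gamma_{\mathbf s}=(\ell,\ \ell s_1-e,\ \ell s_2-2e,\ \dots,\ \ell s_\ell-\ell e).\]

\begin{itheorem}[Yvonne's conjecture]\label{B}
Let $e<\infty$ and $s_a-s_{a+1}\geq n$ for all $a$. For this deformation, the multiplicities in the Jantzen layers of the Weyl modules are the coefficients of Uglov's canonical basis \cite{Ug} of the level $\ell$ Fock space.\footnote{We read the dominance condition as in the examples of \cite{Yv}; the definition in its arXiv version prints the difference in the opposite order. Sources also differ by conjugation of multipartitions, which replaces $\mathbf s$ by $(-s_\ell,\dots,-s_1)$. We use the labelling of \cite{We2}.}
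\end{itheorem}

For other multicharges, Yvonne suggested replacing the $q$-Schur algebra by another cover of the Ariki--Koike algebra. Webster \cite{We1,We2} attached such a cover $T^\vartheta$, a quotient of a weighted KLR algebra, to each real regular $\vartheta$.

\begin{itheorem}\label{C}
Let $\vartheta$ lie in any chamber $C$. For every deformation with direction in $\C^\times\cdot C$, the Jantzen filtration of each standard module of $T^\vartheta$ is its grading filtration.

In particular, let $e<\infty$ and let $\mathbf s$ be arbitrary. Consider category $\cO$ for the rational Cherednik algebra of $\Z/\ell\Z\wr\fS_n$ with parameters $k=1/e$ and $h_a=s_a/e-a/\ell$, in the notation of \cite{We2}, and deform it by multiplying all parameters by $1+t$. Then the Jantzen layers of standard modules are semisimple, with multiplicities given by Uglov's canonical basis.
\end{itheorem}

One might hope that Theorem \ref{A} holds for all regular directions. It holds for Zariski-generic ones (Remark \ref{generic}), but not for all.

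\begin{itheorem}\label{D}
Let $n=2$, $\ell=4$, $e>2$ and $Q_1=\dots=Q_4=1$. For every regular direction with $z_1+z_2=z_3+z_4$, some Jantzen layer of $W((1),(1),\emptyset,\emptyset)$ is not semisimple.
\end{itheorem}

We do not treat positive characteristic or deformations tangent to a wall, and we do not list all the bad directions.

In level $1$ there is only one direction up to scaling, and the Jantzen multiplicities were found by Shan \cite{Sh}, by extending the method of Beilinson and Bernstein \cite{BB} to an affine parabolic category $\cO$. For $e=\infty$, Weyl modules correspond to parabolic Verma modules, so that case is close to \cite{BB} itself. In general, Yvonne checked the conjecture against the sum formula of \cite{JM}, and its specialization at $v=1$ follows from \cite{SW,We2,RSVV,Lo}. The introductions of \cite{SW} and \cite{We2} suggest that the rest should follow from Koszulity \cite{Mak}. Koszulity identifies the grading and radical filtrations, but by Theorem \ref{D} it cannot by itself determine the Jantzen filtration. Mathas \cite[\S4.1]{Mat} names this comparison as the obstacle in higher level, and Song and Wang \cite{SoW} recently listed an analogous statement as an open problem.

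The idea of deducing Jantzen's conjecture from hard Lefschetz for a contracting $\C^\times$-action \cite{BL} is due to Grojnowski, and to Soergel \cite{So} and K\"ubel. It was applied to quantum loop algebras and quiver Hecke algebras by Fujita and Hernandez \cite{FH}, and to graded Hecke algebras by Ciubotaru \cite{Ci}. Droschl \cite{Dr} treats parabolic induction for $p$-adic $\mathrm{GL}_n$ through hyperbolic restriction for the linear quiver. The results in \cite{Ci,Dr} concern rational directions. For Soergel bimodules, Williamson \cite{Wi} reached all real dominant directions by an algebraic induction, and found that a non-dominant direction can fail for $\mathfrak{sl}_4$. Theorem \ref{D} is a small instance of the same phenomenon; see also \cite{Ci}.

Our proof has two new geometric ingredients. The torus attached to a multipartition does not contract the space of quiver representations, and we handle its positive and negative weights together by means of a single projective morphism. To reach irrational directions, we show that the Hodge--Riemann relations make certain ratios of Gram minors monotone along the chamber.

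The paper is organized as follows.
\begin{itemize}
\item Section \ref{s2} deforms the quiver Schur algebra and compares it with the deformed cyclotomic $q$-Schur algebra.
\item Section \ref{s3} proves the local hard Lefschetz theorem. It is independent of Section \ref{s2}.
\item Section \ref{s4} realizes deformed Weyl modules by hyperbolic restriction.
\item Section \ref{s5} proves Theorems \ref{A}--\ref{D}. Only Theorems \ref{B} and \ref{C} use the results of \cite{We1,We2}.
\end{itemize}

\section{The deformed quiver Schur algebra}\label{s2}

All our algebras split according to residues. So we fix a dimension vector $(d_i)_{i\in\Z/e\Z}$ with $\sum d_i=n$ (read $\Z$ for $\Z/e\Z$ if $e=\infty$) and work in the corresponding summand. Sheaves are objects of the equivariant derived categories of \cite{BL}, and $\Ext$ denotes the sum over all degrees. Coefficients are complex unless we say otherwise.

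\subsection{Flag data and convolution algebras}
Let $G=\prod_i\mathrm{GL}(d_i)$, with diagonal torus $T$. Let $x_1,\dots,x_n$ be the coordinates on $\ft$, and let $\res k$ be the vertex to which $x_k$ belongs. Put
\[V=\bigoplus_i\Hom(\C^{d_i},\C^{d_{i+1}})\oplus\bigoplus_{a=1}^\ell\Hom(\C^{d_{s_a}},\C).\]
Let $F=(\C^\times)^{\ell+1}$, with coordinates $h,z_1,\dots,z_\ell$ on $\mathfrak f$. We let $F$ scale the summands so that the weights of $T\times F$ on $V$ are
\[x_k-x_l-h\quad(\res k=\res l+1),\qquad z_a-x_k\quad(\res k=s_a).\]
Write $S=H^\bullet_F(\mathrm{pt})=\C[h,z_1,\dots,z_\ell]$, with graded maximal ideal $\fm$, and $\cZ=H^\bullet_{G\times F}(\mathrm{pt})$. Hats denote completions, and $K$ is the fraction field of $\hat S$. A deformation is a local homomorphism $\hat S\to R$. The Weyl group of a subgroup $P\supset T$ is written $\fS_P$.

\begin{definition}
A {\bf flag datum} $\varphi=(P,U)$ is a parabolic subgroup $T\subset P\subset G$ together with a $P\times F$-stable subspace $U\subset V$. We put $\fQ_\varphi=G\times_PU$ and $\cF_\varphi=p_*\C_{\fQ_\varphi}[\dim\fQ_\varphi]$, where $p\colon\fQ_\varphi\to V$ is the action map.
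\end{definition}

The complex $\cF_\varphi$ is self-dual, and it is a sum of shifted simple perverse sheaves by the decomposition theorem. We use two kinds of flag data.
\begin{itemize}
\item A {\bf Schur datum} $\gmu$ divides $\{1,\dots,n\}$ into an ordered list of nonempty blocks, and distributes the blocks in order among components $0,1,\dots,\ell$. The roots of $P$ are the $x_k-x_l$ with $\operatorname{block}(k)\leq\operatorname{block}(l)$. The weights of $U$ are the $x_k-x_l-h$ with $\operatorname{block}(k)<\operatorname{block}(l)$ and the $z_a-x_k$ with $a\leq\comp(k)$. The datum is {\bf violating} if component $0$ is nonempty. The $\fQ_\gmu$ are the spaces of \cite[\S4]{SW}.
\item A point $\varphi\in(\ft\oplus\mathfrak f)_\R$, called a {\bf loading}, defines the datum whose roots are those $\geq0$ on $\varphi$ and whose weights are those $>0$ on $\varphi$.
\end{itemize}
A point $\xi\in\ft_\R$ with distinct nonzero coordinates is of both kinds. Its blocks are singletons, lying in component $0$ if $\xi_k>0$ and in component $\ell$ if $\xi_k<0$.

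The {\bf deformed quiver Schur algebra} is
\[A=\Ext_{G\times F}\Big(\bigoplus_\gmu\cF_\gmu,\bigoplus_\gmu\cF_\gmu\Big),\]
where $\gmu$ runs over the Schur data up to $\fS_G$. It has idempotents $1_\gmu$.

\begin{lemma}\label{basic}
For any flag data, $\Ext_{G\times F}(p_*\C_{\fQ_\varphi},p_*\C_{\fQ_{\varphi'}})$ is concentrated in even degrees and free over $\cZ$. The algebra $A$ acts faithfully on $\bigoplus_\gmu H^\bullet_{G\times F}(\fQ_\gmu)=\bigoplus_\gmu S[x]^{\fS_P}$. It is generated by the polynomials and by the following maps from $(P,U)$ to $(P',U')$, whose action we give up to sign.
\begin{itemize}
\item A {\bf split} of one block into two, or a {\bf right shift} of a block into the next component, multiplies by the product of the weights of $U'/U$.
\item A {\bf left shift}, the reverse of a right shift, acts as the identity.
\item A {\bf merge}, the reverse of a split, sends $f$ to $\sum_{w\in\fS_{P'}/\fS_P}w(f/E)$, where $E$ is the product of the weights of $\fp'/\fp$.
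\end{itemize}
\end{lemma}

\begin{proof}
The Ext space is the equivariant Borel--Moore homology of $\fQ_\varphi\times_V\fQ_{\varphi'}$ \cite[\S8.6]{CG}. This variety is a finite union of vector bundles over the orbits $G/(P\cap wP'w^{-1})$, which gives the first claim. Faithfulness follows from freeness and localization, since the $T\times F$-fixed points are isolated.

By freeness, restricting the group of equivariance amounts to a base change from $\cZ$. So $A/\fm A$ is the algebra $\tilde A^{\nu}$ of \cite[\S4]{SW}, which has the stated generators by \cite[Proposition 4.5]{SW}. They generate $A$ by the graded Nakayama lemma. The formulas are the Euler class and integration formulas of \cite[Propositions 3.4 and 4.6]{SW}, applied to $T\times F$.
\end{proof}

\subsection{The cyclotomic $q$-Schur algebra}
From now on $\sq=q\exp(h)$ and $\sQ_a=Q_a\exp(z_a)$ lie in $\hat S$. The affine Hecke algebra has generators $T_k$ and $X_k^{\pm1}$, with $(T_k+1)(T_k-\sq)=0$ and $T_kX_kT_k=\sq X_{k+1}$. Let $\fH^{\mathrm{aff}}$ be its completion at the central character given by our residues. Its polynomial subalgebra is $\cO=\bigoplus_{\mathbf i}\hat S[[x_1,\dots,x_n]]$, summed over residue sequences, with $X_k=q^{i_k}\exp(x_k)$ on the summand $\mathbf i$. The Ariki--Koike algebra $\fH$ is the quotient by $\prod_a(X_1-\sQ_a)$.

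For a multicomposition $\mu=(\mu^{(0)},\dots,\mu^{(\ell)})$ of $n$ without zero parts, let
\[u_\mu=\prod_{k=1}^n\ \prod_{a>\comp(k)}(X_k-\sQ_a),\qquad m_\mu=u_\mu\sum_{w\in\fS_\mu}T_w.\]
If $\mu^{(0)}\neq\emptyset$, then $m_\mu=0$ in $\fH$. The cyclotomic $q$-Schur algebra is $\bS=\End_\fH(\bigoplus_\mu m_\mu\fH)$, with idempotents $1_\mu$. Allowing zero parts gives a Morita equivalent algebra.

The next result is a deformed form of the map in \cite[Theorem A]{SW}. The proof by polynomial representations follows \cite{MiS,MaS,We3}; we include it because the signs of the parameters matter later.

\begin{prop}\label{compare}
There is a surjective $\hat S$-algebra map $\hat A=A\otimes_\cZ\hat\cZ\to\bS$. It sends the sum of the $1_\gmu$ with block sizes $\mu$ to $1_\mu$, kills the violating idempotents, and sends polynomials to multiplication by the corresponding elements of $\cO^{\fS_\mu}$.
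\end{prop}

\begin{proof}
Consider the following {\bf elementary maps} $m_\mu\fH^{\mathrm{aff}}\to m_{\mu'}\fH^{\mathrm{aff}}$. They are the left multiplications
\begin{itemize}
\item by an element of $\cO^{\fS_\mu}$, when $\mu'=\mu$;
\item by $1$, for a split or a right shift;
\item by $u_{\mu'}/u_\mu$, for a left shift;
\item by $\sum_wT_w$ over the shortest representatives of $\fS_{\mu'}/\fS_\mu$, for a merge.
\end{itemize}
Let $A'$ be the algebra they generate. Its elements are matrices of left multiplications, so $A'$ maps to $\bS$.

The algebra $\fH^{\mathrm{aff}}$ acts faithfully on $\cO$, viewed as the module induced from the sign representation. Hence $A'$ acts faithfully on $\bigoplus_\mu m_\mu\cO$. On $\cO$ we have $T_k+1=(X_k-\sq X_{k+1})\partial_k$, where $\partial_k$ is the Demazure operator in the variables $X$. Consequently
\[m_\mu=E_\mu\partial_\mu,\qquad E_\mu=u_\mu\prod_{k<l\text{ in one block}}(X_k-\sq X_l),\]
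where $\partial_\mu$ is the Demazure operator of the longest element of $\fS_\mu$. Indeed, both sides change sign under right multiplication by a reflection in $\fS_\mu$, and they have the same coefficient of the longest element.

Dividing by $E_\mu$ therefore identifies $m_\mu\cO$ with $\cO^{\fS_\mu}$. The latter is the completion of $\bigoplus S[x]^{\fS_P}$, summed over the Schur data with block sizes $\mu$. Under this identification splits and right shifts multiply by $E_\mu/E_{\mu'}$, left shifts are the identity, and merges are the relative Demazure operators in $X$.

On each summand of $\cO$, the element $X_k-\sq X_l$ is a unit times $x_k-x_l-h$ if $i_k=i_l+1$, and is a unit otherwise. The same holds for $X_k-X_l$ and $X_k-\sQ_a$ with the corresponding weights. So the elementary maps differ from the generators in Lemma \ref{basic} by invertible elements of the rings $\cO^{\fS_\mu}$. Thus $A'=\hat A$.

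It remains to prove surjectivity. By \cite[\S6]{DJM}, the algebra $\bS$ is spanned by products $\phi_{\mathsf S}\phi_{\mathsf T}^*$. Here $\mathsf S$ is a semistandard $\la$-tableau of some type $\mu$, and $\phi_{\mathsf S}(m_\la)=\sum_wT_wu_\la$, summed over the double coset in $\fS_\mu\backslash\fS_n/\fS_\la$ determined by $\mathsf S$. The anti-involution $*$ permutes the elementary maps, so we need only factor $\phi_{\mathsf S}$.

First split the rows of $\la$ into blocks of equal entries. Then sort the blocks by their entries, keeping blocks with equal entries in order, and move each block with entry $i_a$ into component $a$. Finally merge the blocks with equal entries. An entry $i_a$ occurs only in components $\leq a$, so the sorting uses only right shifts and exchanges of adjacent blocks within one component. Realize each exchange $w$ as left multiplication by $T_w$. The lengths add, so the composite is $\phi_{\mathsf S}$. An exchange lies in an ordinary $\sq$-Schur algebra. That algebra is generated by divided powers \cite{BLM}, each of which is a split followed by a merge.
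\end{proof}

For a box $b=(i,j,a)$ in row $i$ and column $j$ of component $a$, put
\[\res b=s_a+j-i,\qquad c(b)=z_a+(j-i)h.\]
Let $\mathsf t^\la$ be the tableau which numbers the boxes of $\la$ along the rows. We recall from \cite{DJM,JM} the following facts about the Weyl module $W_{\hat S}(\la)$.
\begin{itemize}
\item It is free over $\hat S$, and $W_K(\la)$ is absolutely simple.
\item It is generated by the rank one weight space $1_\la W_{\hat S}(\la)$. A function in $\cO^{\fS_\la}$ acts there by substituting the residue and the value $c(b)$ of the box $b$ numbered $k$ in $\mathsf t^\la$ for $i_k$ and $x_k$.
\item Its weight space for $(\emptyset,\dots,\emptyset,(1^n))$ is the Specht module. Over $K$ this is a sum of distinct one-dimensional eigenspaces for the $x_k$, one for each standard tableau.
\end{itemize}
The bilinear form is contravariant and is unimodular on $1_\la W_{\hat S}(\la)$. So for any deformation, $J^kW(\la)$ is the reduction modulo $t$ of
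\begin{equation}\label{jdef}
\{w\in W_R(\la)\mid 1_\la\bS w\subset t^k1_\la W_R(\la)\}.
\end{equation}
This description does not involve the anti-involution. It defines a Jantzen filtration for any module generated by a weight space of rank one.

\section{Hyperbolic restriction and hard Lefschetz}\label{s3}

In this section $D$ is any torus, acting linearly on a vector space $V$, and $S=H_D^\bullet(\mathrm{pt})$. Coefficients may be real or complex. Let $V=V^-\oplus V^0\oplus V^+$ with $V^0=V^D$. Let $C\subset\operatorname{Lie}(D)_\R$ be a nonempty open convex cone on which the weights of $V^+$ are positive and those of $V^-$ are negative.

\subsection{A pairing on multiplicity spaces}
Consider the inclusion $i\colon V^0\oplus V^+\to V$ and the projection $\pr\colon V^0\oplus V^+\to V^0$. The functor
\[\cK\mapsto\tilde\cK=i_*\pr^*\cK[\dim V^+]\]
is fully faithful and commutes with Verdier duality $\D$. Its right adjoint is the {\bf hyperbolic restriction} $\cR=\pr_*i^![-\dim V^+]$.

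Call $\cF\in D^b_D(V)$ {\bf split} if $\cR\cF$ and $\cR\D\cF$ are sums of shifted simple perverse sheaves in $D_D^b(V^0)$. Since $D$ acts trivially on $V^0$, we have $\Ext_D(\cK,\cK')=\Ext(\cK,\cK')\otimes S$ for such sums. We write $[\cK:\cL]$ for the graded multiplicity space of a simple perverse sheaf $\cL$ in $\cK$.

Fix the intersection complex $\cL$, with constant coefficients, of an irreducible closed subvariety $O\subset V^0$. For split $\cF$, put
\[N=\Ext_D(\tilde\cL,\cF),\qquad N'=\Ext_D(\cF,\tilde\cL).\]
Composition, followed by the projection $\Ext_D(\tilde\cL,\tilde\cL)=\Ext(\cL,\cL)\otimes S\to S$, gives a pairing $\langle-,-\rangle\colon N'\times N\to S$. Let $\Delta(\cF)$ and $\Delta'(\cF)$ be the quotients of $N$ and $N'$ by its kernels. These are additive functors of $\cF$, for morphisms of all degrees, and $\Delta'(\cF)\cong\Delta(\D\cF)$.

\begin{lemma}\label{free}
We have $\Delta(\cF)\cong[\cR\cF:\cL]\otimes S$. The pairing between $\Delta'(\cF)$ and $\Delta(\cF)$ becomes perfect once the nonzero weights of $V$ are inverted.
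\end{lemma}

\begin{proof}
By adjunction $N=\Ext_D(\cL,\cR\cF)$. The pairing is obtained from the composition pairing between $\Ext_D(\cR\cF,\cL)$ and $N$ through the map $\cR\colon N'\to\Ext_D(\cR\cF,\cL)$. This composition pairing descends to a perfect pairing between $[\cR\cF:\cL]\otimes S$ and its dual.

The Euler class of $V/V^0$ acts by zero on equivariant sheaves on $V\setminus V^0$. So after inverting it, $\cR$ is bijective on all Ext spaces (the localization theorem). Both claims follow, since $[\cR\cF:\cL]\otimes S$ is torsion free.
\end{proof}

Choose homogeneous bases of $\Delta(\cF)$ and $\Delta'(\cF)$, and let $g$ be the Gram matrix. Its entries are polynomial functions on $\operatorname{Lie}D$. For $d\in\Z$, let $g_d$ be the submatrix formed by the basis vectors of degrees $d,d-2,d-4,\dots$.

\begin{theorem}\label{HL}
Let $\cF$ be a split perverse sheaf underlying a $D$-equivariant polarizable pure real Hodge module. Then each $g_d$ is square, and $\det g_d$ has no zero on $C$. The same holds for every direct summand of $\cF\otimes\C$.
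\end{theorem}

The matrix $g_d(\gamma)$ gives the pairing between the degree $d$ parts of $\Delta'(\cF)$ and $\Delta(\cF)$ after restricting polynomials to the line through $\gamma$. So its invertibility is independent of the bases, and it passes to direct summands. Hence we may work over $\R$ for the rest of this section.

A polarization identifies $\Delta'(\cF)$ with $\Delta=\Delta(\cF)$. The resulting form is symmetric or skew-symmetric on each of the even and odd parts of $\Delta$. We use the same basis on both sides, so $g_d$ is square. Let $\Delta_d$ be the real span of the basis vectors of degrees $d,d-2,\dots$.

\subsection{Lefschetz modules}
Take cocharacters $\gamma_1,\dots,\gamma_r\in C$ and integers $m_1,\dots,m_r\geq0$ with sum $m$. Let
\[\Delta[\mathbf t]=\Delta\otimes_S\R[t_1,\dots,t_r],\qquad\text{where } f\in S\text{ maps to } f\big(\textstyle\sum t_i\gamma_i\big).\]
For $y,y'\in\Delta[\mathbf t]$, let $(y',y)$ be the coefficient of $\prod t_i^{m_i}$ in $\langle y',y\rangle$. Let $M$ be the quotient of $\Delta[\mathbf t]$ by the kernel of this form, and let $M^j$ be its part of degree $m+j$.

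\begin{lemma}\label{mix}
There is a graded automorphism $\mathsf C$ of $M$, commuting with the $t_i$, such that for all $\eta=\sum c_it_i$ with $c_i\in\Z_{>0}$:
\begin{enumerate}
\item $\eta^j\colon M^{-j}\to M^j$ is bijective for all $j\geq0$;
\item $(\mathsf Cy',\eta y)$ is symmetric and positive definite on $\{y\in M^{-1}\mid\eta^2y=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\B=\prod_i\mathbb P^{m_i}$, with hyperplane classes $t_i$. The cocharacters define a principal $D$-bundle on $\B$, for which a weight $\chi$ gives the line bundle $\cO(\chi(\gamma_1),\dots,\chi(\gamma_r))$. A subscript $\B$ denotes associated bundles and sheaves.

Both $V^+_\B$ and the dual of $V^-_\B$ are globally generated. So there are vector spaces $\Gamma^\pm$, a surjection $\B\times\Gamma^+\to V^+_\B$, and an embedding of $V^-_\B$ as a subbundle of $\B\times\Gamma^-$. We obtain maps
\[V_\B\xleftarrow{\ \kappa\ }X=V^-_\B\times V^0\times\Gamma^+\xrightarrow{\ \pi\ }Y=\Gamma^-\times V^0\times\Gamma^+.\]
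The map $\kappa$ is a surjection of vector bundles over $\B$, so $\kappa^*$ is fully faithful. The variety $X$ is closed in $\B\times Y$, so $\pi$ is projective and $\eta$ is relatively ample.

Let $\cF_X$ and $\cL_X$ be the perverse shifts of $\kappa^*\cF_\B$ and $\kappa^*\tilde\cL_\B$. Then $\cF_X$ underlies a polarized pure Hodge module. Let $\cL_Y$ be the intersection complex of $0\times O\times\Gamma^+$. Over $0\times V^0\times\Gamma^+$ the map $\pi$ is a trivial fibration with fibre $\B$. Thus $\pi^*\cL_Y=\cL_X[-m]$ and $\pi^!\cL_Y=\cL_X[m]$. Since $\cF$ is split, adjunction gives
\begin{align*}
\Hom(\cL_Y,\pi_*\cF_X[j])&=(N\otimes_SH^\bullet(\B))^{m+j},\\
\Hom(\pi_*\cF_X[j],\cL_Y)&=(N'\otimes_SH^\bullet(\B))^{m-j}.
\end{align*}
Composition, with values in $\End\cL_Y=\R$, becomes $\int_\B\langle-,-\rangle$. This is the form $(-,-)$. By the decomposition theorem, the quotient of the first space by the kernel of composition is $\Hom(\cL_Y,\pH^j\pi_*\cF_X)$. Hence this last space is $M^j$.

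We now apply Saito's theorem \cite[Th\'eor\`eme 5.3.1]{Sa}. It says that the $\pH^j\pi_*\cF_X$ are pure Hodge modules, that $\eta^j\colon\pH^{-j}\to\pH^j$ is an isomorphism, and that the pairing induced by $\eta^j$ polarizes $\ker\eta^{j+1}\subset\pH^{-j}$, up to a sign independent of $\eta$. This gives (1).

The summand of $\pH^j\pi_*\cF_X$ with strict support $0\times O\times\Gamma^+$ is generically a polarizable variation of Hodge structure, and $M^j$ is its space of flat sections. By the theorem of the fixed part, $M^j$ is a constant sub-Hodge structure, and the $t_i$ are morphisms of type $(1,1)$. So (2) holds with $\mathsf C$ equal to the Weil operator, up to sign.
\end{proof}

\subsection{The proof of Theorem \ref{HL}}

\subsubsection*{Step 1: rational directions}
Let $\gamma\in C$ be a cocharacter, and suppose that $w\in\Delta_d$ is orthogonal to $\Delta_d$ for the form $g(\gamma)$. For large $k$, apply Lemma \ref{mix} with $r=1$ and $m=d+k$. After inserting powers of $t=t_1$, the vector $w$ gives an element of $M^{-k}$, and our assumption says that $t^kw=0$ in $M^k$. By (1), $w=0$ in $M^{-k}$. This means that $w$ is orthogonal to $\Delta_{d+2k}$.

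As $k$ is large, $w$ lies in the kernel of $g(\gamma)$. So $w=0$ by Lemma \ref{free}. By homogeneity, $\det g_d$ is nonzero at all rational points of $C$. For degree reasons it follows that $\Delta_d=0$ for $d<0$, and that $g_0$ is constant.

\subsubsection*{Step 2: monotonicity}
Let $d\geq1$ and $f=\det g_d/\det g_{d-2}$. We claim that
\begin{equation}\label{mono}
(\partial_\delta f^2)(\gamma)\geq0\qquad\text{for all cocharacters }\gamma,\delta\in C.
\end{equation}
Write $g$ for $g(\gamma)$ and $\dot g$ for $(\partial_\delta g)(\gamma)$. Let $\Pi\subset\Delta_d$ be the orthogonal complement of $\Delta_{d-2}$, and let $\beta$ and $\dot\beta$ be the restrictions of $g$ and $\dot g$ to $\Pi$. By Step 1, $\beta$ is nondegenerate. It is the Schur complement of $g_{d-2}$ in $g_d$. The derivative of this Schur complement is $\dot\beta$, because the derivative of the projection onto $\Pi$ has image in $\Delta_{d-2}$. Hence
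\[(\partial_\delta f^2)(\gamma)=2f(\gamma)^2\tr(\beta^{-1}\dot\beta).\]

Apply Lemma \ref{mix} with $(\gamma_1,\gamma_2)=(\gamma,\delta)$ and $(m_1,m_2)=(d,1)$. Write $t=t_1$ and $\epsilon=t_2$, so that $\epsilon^2=0$ on $M$. Suppressing powers of $t$, an element of $M^{-1}$ is represented by $y=u+\epsilon w$ with $u\in\Delta_d$ and $w\in\Delta_{d-2}$. For $y'=u'+\epsilon w'$ of degree $k=d$ or $k=d-2$, we have
\[\langle y',y\rangle\equiv g(u',u)\,t^{(d+k)/2}+\big(\dot g(u',u)+g(w',u)+g(u',w)\big)\,t^{(d+k)/2-1}\epsilon\pmod{\epsilon^2}.\]
Consider the $\mathsf C$-stable subspace $E=\{y\in M^{-1}\mid t^2y=t\epsilon y=0\}$. It is killed by every $\eta^2$. Taking $k=d-2$, we see that $y\in E$ if and only if
\[u\in\Pi\quad\text{and}\quad g(u',w)=-\dot g(u',u)\ \text{ for all }u'\in\Delta_{d-2}.\]
By Step 1 the second condition determines $w$ from $u$. So we get a surjection $\Pi\to E$. Taking $k=d$ gives
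\[(y',\epsilon y)=\beta(u',u),\qquad(y',ty)=\dot\beta(u',u)\qquad\text{for }y,y'\in E.\]
As $\beta$ is nondegenerate, $\Pi\cong E$.

By Lemma \ref{mix}(2), the form $c_1\dot\beta(\mathsf C-,-)+c_2\beta(\mathsf C-,-)$ is symmetric and positive definite for all positive integers $c_1,c_2$. So both terms are symmetric and positive semidefinite, and the second is definite. Therefore $\tr(\beta^{-1}\dot\beta)\geq0$, which proves \eqref{mono}.

\subsubsection*{Step 3: real directions}
By induction on $d$, we may assume that $\det g_{d-2}$ has no zero on $C$. Then $f$ is smooth on $C$. By homogeneity and continuity, \eqref{mono} holds for all $\gamma,\delta\in C$. Given $\gamma\in C$, choose a rational point $\gamma_0$ so close to $\gamma/2$ that $\gamma_0$ and $\gamma-\gamma_0$ lie in $C$. Integrating \eqref{mono} along the segment from $\gamma_0$ to $\gamma$ gives $f(\gamma)^2\geq f(\gamma_0)^2>0$. \qed

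\section{Geometric Weyl modules}\label{s4}

We return to the notation of Section \ref{s2}. Fix a chamber $C$ and a multipartition $\la$ with our residues, and index the coordinates $x_k$ by the boxes of $\la$.

\subsection{Restriction to the fixed locus}
Define $\sigma\colon F\to T\times F$ to be the section given by $x_b\mapsto c(b)$. We apply Section \ref{s3} to the torus $D=\sigma(F)$, which we identify with $F$.

Every nonzero weight of $D$ on $V$ or $\fg$ is, up to sign, one of the forms \eqref{walls}. So $C$ determines decompositions $V=V^-\oplus V^0\oplus V^+$ and $\fg=\fg^-\oplus\fg^0\oplus\fg^+$, and likewise for any $D$-stable subquotient. Let $G^0\subset G^+$ be the Levi and parabolic subgroups with Lie algebras $\fg^0$ and $\fg^0\oplus\fg^+$. Note that $G^0\times F=G^0\times D$.

The space $V^0$ is a product over the nonempty components of $\la$. Each factor parametrizes a representation of an equioriented linear quiver, whose vertices are the diagonals of that component, together with one linear functional at one vertex. Such a representation is a sum of segments, each of dimension at most $1$ at that vertex. So its automorphism group has finitely many orbits on the functionals, and $G^0$ has finitely many orbits on $V^0$. The stabilizers are open in affine spaces, hence connected. Thus the simple $G^0$-equivariant perverse sheaves on $V^0$ are the intersection complexes of orbit closures, with constant coefficients.

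A flag datum $\varphi=(P,U)$ gives a datum $(P\cap G^0,U^0)$ for $(G^0,V^0)$. Let $\fQ^0_\varphi$ and $\cF^0_\varphi$ be its variety and sheaf, and put
\begin{equation}\label{deg}
\deg\varphi=\dim(V/U)^++\dim U^--\dim(\fg/\fp)^+-\dim\fp^-.
\end{equation}
The following is a form of Lusztig's restriction formula \cite[\S4]{Lu}. It holds with real or complex coefficients.

\begin{lemma}\label{restrict}
In $D^b_{G^0\times F}(V^0)$ we have
\[\cR\cF_\varphi\cong\bigoplus_{w\in\fS_{G^0}\backslash\fS_G/\fS_P}\cF^0_{w\varphi}[-\deg(w\varphi)-\dim\fg^-].\]
\end{lemma}

\begin{proof}
Stratify $p^{-1}(V^0\oplus V^+)$ by the $G^+$-orbits on $G/P$. Write $w\varphi=(P',U')$ and $n^\pm=\dim(\fg/\fp')^\pm+\dim U'^\pm$. The stratum for $w$ is $G^+\times_{G^+\cap P'}(U'^0\oplus U'^+)$. It is smooth, of codimension $n^-$ in $\fQ_\varphi$, and it is an affine space bundle of rank $n^+$ over $\fQ^0_{w\varphi}$.

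By base change, $\cR\cF_\varphi$ is therefore an iterated extension of the complexes $\cF^0_{w\varphi}[n^+-n^--\dim V^+]$. These are the stated shifts. They are all pushforwards of constant sheaves, shifted by amounts of the same parity. The extensions split, because odd Ext spaces between such pushforwards vanish, as in Lemma \ref{basic}.
\end{proof}

Call a complex {\bf admissible} if it is a finite sum of shifts of summands of the $\cF_\varphi$. Admissible complexes are split by the lemma. From now on we lower the gradings of $\Delta$ and $\Delta'$ by $\dim\fg^-$. Then
\begin{equation}\label{weights}
\Delta(\cF_\varphi)\cong\bigoplus_w[\cF^0_{w\varphi}:\cL]\otimes S,\quad\text{with the $w$-summand raised in degree by $\deg(w\varphi)$.}
\end{equation}
The ring $S[x]^{\fS_P}$ acts by cup product, so it respects the filtration in the proof above. Since $D$ acts trivially on $\fQ^0_{w\varphi}$, the ring acts on the $w$-th piece through restriction to $D$, up to nilpotent operators. Different double cosets give different characters. So over $K$ the summands in \eqref{weights} correspond to the generalized eigenspaces of $S[x]^{\fS_P}$.

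Now let $\cF$ be a finite sum of complexes $\cF_\varphi$, and map $\cZ$ to $S$ by $\sigma$. By Lemma \ref{basic} and localization,
\[\Ext_{G\times F}(\cF,\cF)\otimes_\cZ K\cong\Ext_D(\cF,\cF)\otimes_SK\cong\Ext(\cR\cF,\cR\cF)\otimes K.\]
By \cite[Theorem 8.6.12]{CG}, the simple modules of this algebra are the nonzero spaces $[\cR\cF:\cL]\otimes K=\Delta(\cF)\otimes_SK$, as $\cL$ varies.

By Proposition \ref{compare}, $W_K(\la)$ is a simple module over $A\otimes_\cZ K$. So there is an $\cL=\cL_\la$, whose functors we denote by $\Delta_\la$ and $\Delta'_\la$, such that
\begin{equation}\label{fibre}
W_K(\la)\cong\bigoplus_\gmu\Delta_\la(\cF_\gmu)\otimes_SK.
\end{equation}

\subsection{Highest weights}

\begin{definition}
A flag datum $\varphi$ is a {\bf highest weight} for $\la$ if $\Delta_\la(\cF_\varphi)$ has rank one and is generated in degree $0$.
\end{definition}

\begin{prop}\label{hw}\hfill
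\begin{enumerate}
\item Let $\gamma\in C$, let $\xi\in\ft_\R$ have distinct nonzero coordinates, and let $\psi$ be the loading $\sigma(\gamma)+\varepsilon\xi$ for small $\varepsilon>0$. If $\Delta_\la(\cF_\psi)$ has rank one, then $\psi$ is a highest weight. This is the case for $\xi_b=-\mathsf t^\la(b)$.
\item Let $\varphi$ be any highest weight, and let $u,u'$ generate $\Delta_\la(\cF_\varphi)$ and $\Delta'_\la(\cF_\varphi)$. For every admissible $\cG$,
\[\Delta_\la(\cG)=\Ext_{G\times F}(\cF_\varphi,\cG)\,u,\qquad\Delta'_\la(\cG)=u'\Ext_{G\times F}(\cG,\cF_\varphi).\]
\item There is a unique simple admissible perverse sheaf $\cG_\la$ for which $\Delta_\la(\cG_\la)$ is nonzero in degree $0$. It is a summand of $\cF_\varphi$ for every highest weight $\varphi$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose that $\xi'\in\ft_\R$ has distinct nonzero coordinates, one of which is positive. Then $\xi'$ is a violating Schur datum, so $\Delta_\la(\cF_{\xi'})=0$ by \eqref{fibre}. By \eqref{weights}, $\cL_\la$ does not occur in $\cF^0_{\xi'}$.

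Now let $w\notin\fS_{G^0}$. Then $w\psi=\sigma(\gamma)+\xi'$ with $\xi'=w\sigma(\gamma)-\sigma(\gamma)+\varepsilon w\xi$. The vector $w\sigma(\gamma)-\sigma(\gamma)\in\ft_\R$ is nonzero and its coordinates sum to $0$. So $\xi'$ is as above. The weights of $V^0$ and $\fg^0$ vanish on $\sigma(\gamma)$, so $\cF^0_{w\psi}=\cF^0_{\xi'}$.

Hence only $w=1$ contributes to \eqref{weights}. All four terms of $\deg\psi$ vanish, so
\[\Delta_\la(\cF_\psi)\cong[\cF^0_\xi:\cL_\la]\otimes S.\]
If this has rank one, it is generated in degree $0$, because $\cF^0_\xi$ is self-dual. For $\xi=-\mathsf t^\la$, the multiplicity $[\cF^0_\xi:\cL_\la]$ is the dimension of the $\mathsf t^\la$-eigenspace of the Specht module over $K$, which is $1$.

(2) The second equality follows from the first by duality. We first prove the first equality for $\varphi=\psi$, with $\xi=-\mathsf t^\la$. The variety $\fQ_\psi$ is induced from the $G^+$-variety $\fQ^0_\xi\times_{V^0}(V^0\oplus V^+)$. So, up to shift and naturally in $\cG$,
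\[\Ext_{G\times F}(\cF_\psi,\cG)\cong\Ext_{G^+\times F}(\widetilde{\cF^0_\xi},\cG)\cong\Ext_{G^0\times F}(\cF^0_\xi,\cR\cG).\]
By naturality this isomorphism is $a\mapsto\cR a\circ\iota$, for a fixed map $\iota\colon\cF^0_\xi\to\cR\cF_\psi$.

By Lemma \ref{restrict}, $\Delta_\la(\cG)$ is spanned over $S$ by $G^0\times F$-equivariant maps $\cL_\la\to\cR\cG$. Since $\cL_\la$ is a summand of $\cF^0_\xi$, each of them extends to $\cF^0_\xi$. So it factors as a map $\cL_\la\to\cR\cF_\psi$ followed by some $\cR a$. This proves (2) for $\psi$.

For a general highest weight $\varphi$, let $u_\psi$ and $u'_\psi$ be the generators for $\psi$. We have just seen that $u'=u'_\psi a'$ for some $a'\colon\cF_\varphi\to\cF_\psi$ of degree $0$. By Lemma \ref{free}, $\langle u'_\psi,a'u\rangle=\langle u',u\rangle\neq0$. So $a'u$ is a nonzero element of degree $0$ in $Su_\psi$, that is, a nonzero scalar multiple of $u_\psi$. Hence $u$ also generates.

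(3) Let $\varphi$ be a highest weight, and decompose $\cF_\varphi$ into shifted simple perverse sheaves. Exactly one summand $\cG_\la[k]$ has nonzero $\Delta_\la$. Its dual is also a summand with nonzero $\Delta_\la$, so $k=0$. For simple $\cG$, part (2) shows that the degree $0$ part of $\Delta_\la(\cG)$ is $\Hom(\cG_\la,\cG)\,u$. This is nonzero exactly when $\cG\cong\cG_\la$.
\end{proof}

\subsection{The combinatorics of degrees}
Let $\gla$ be the Schur datum whose blocks are the rows of $\la$, in their own components. The next lemma is the only place where dominance is used.

\begin{lemma}\label{rows}
If $C$ is the dominant chamber, then $\gla$ is a highest weight for $\la$.
\end{lemma}

\begin{proof}
By \eqref{fibre} and our description of $1_\la W_K(\la)$, the module $\Delta_\la(\cF_\gla)$ has rank one and comes from $w=1$ in \eqref{weights}. Since $\cF^0_\gla$ is self-dual, its generator has degree $\deg\gla$. We must show that $\deg\gla=0$.

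Write characters of $D$ as Laurent polynomials in $\sq$ and the $\sQ_a$, and let a bar invert these variables. Call a monomial {\bf relevant} if it is congruent to $1$ modulo $\fm$. For a row $r$ in component $a(r)$, put $\rho_r=\sum_{(i,j,a)\in r}\sQ_a\sq^{j-i}$. By \eqref{deg}, $\deg\gla$ is the virtual dimension of the negative part of $U+(V/U)^*-\fp-(\fg/\fp)^*$. The character of this virtual representation consists of the relevant terms of
\[\Theta=\sum_{r<r'}(\sq+\sq^{-1}-2)\rho_r\bar\rho_{r'}+\sum_r\Big((\sq-1)\rho_r\bar\rho_r+\sum_{a\leq a(r)}\sQ_a\bar\rho_r+\sum_{a>a(r)}\bar\sQ_a\rho_r\Big).\]

The terms involving two different components are multiples of $\sQ_a\bar\sQ_b\sq^k$ with $a<b$ and $|k|<n$. The relevant ones are positive on $C$ by \eqref{walls}.

It remains to consider the terms within one component, with rows of lengths $\la_1\geq\la_2\geq\cdots$. Here $\sQ_a$ cancels, so we may set it equal to $1$. Then $(\sq-1)\rho_i=\sq^{\la_i+1-i}-\sq^{1-i}$. Also $\sq+\sq^{-1}-2=(1-\sq^{-1})(\sq-1)$. So the coefficient of $\bar\rho_{i'}$ telescopes to
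\[\sq^{\la_{i'}+1-i'}+\sum_{i<i'}\big(\sq^{\la_i+1-i}-\sq^{\la_i-i}\big).\]
Multiplying by $\bar\rho_{i'}=\sum_{j=1}^{\la_{i'}}\sq^{i'-j}$ gives only powers $\sq^k$ with $1\leq k\leq n$. The relevant ones are again positive on $C$. So $\Theta$ has no relevant negative terms, and $\deg\gla=0$.
\end{proof}

\begin{corollary}\label{weyl}
For the dominant chamber, $W_{\hat S}(\la)\cong\bigoplus_\gmu\Delta_\la(\cF_\gmu)\otimes_S\hat S$ as $\hat A$-modules.
\end{corollary}

\begin{proof}
Scale \eqref{fibre} so that it matches the generators of the rank one weight spaces for $\gla$. This vector generates the left side by Proposition \ref{compare}, and the right side by Proposition \ref{hw}(2) and Lemma \ref{rows}.
\end{proof}

For $e>2$, reduction modulo $\fm$ recovers the graded cell module of \cite[Theorem B]{SW}. Indeed, it is generated in degree $0$ by its $\gla$-weight space and killed by the idempotents of lexicographically larger shapes. So it is a quotient of that cell module, and both have bases indexed by the semistandard tableaux.

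\section{Jantzen filtrations and graded multiplicities}\label{s5}

\subsection{The main theorem}
Let $C$ be any chamber. Let $\cF$ be a finite sum of complexes $\cF_\varphi$ which includes a highest weight for $\la$. By Proposition \ref{hw}, the module $\Delta_\la(\cF)$ over $B=\Ext_{G\times F}(\cF,\cF)$ is generated by a weight space of rank one. So every deformation gives a Jantzen filtration on $\bar\Delta_\la(\cF)=\Delta_\la(\cF)/\fm\Delta_\la(\cF)$, as in \eqref{jdef}.

Decompose $\cF=\bigoplus_\cG\cG\otimes[\cF:\cG]$ over simple perverse sheaves $\cG$. The spaces $[\cF:\cG]$ are the graded simple $B$-modules. The basic algebra $\bigoplus\Ext_{G\times F}(\cG,\cG')$ is non-negatively graded and semisimple in degree $0$. The $k$-th term of the grading filtration is
\[\bigoplus_\cG\bar\Delta_\la(\cG)^{\geq k}\otimes[\cF:\cG],\]
and its layers are semisimple. By Proposition \ref{hw}(3), the head of $\bar\Delta_\mu(\cF)$ is $[\cF:\cG_\mu]$ whenever $\cF$ includes a highest weight for $\mu$. Its graded multiplicity in $\bar\Delta_\la(\cF)$ is
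\begin{equation}\label{dC}
d^C_{\la\mu}(v)=\sum_k\dim\bar\Delta_\la(\cG_\mu)^k\,v^k.
\end{equation}
This depends only on the chamber, and not on $\cF$.

\begin{theorem}\label{main}
For every deformation with direction in $\C^\times\cdot C$, the Jantzen filtration of $\bar\Delta_\la(\cF)$ is the grading filtration.
\end{theorem}

\begin{proof}
Let $\gamma$ be the direction, and let $u,u'$ be as in Proposition \ref{hw}(2). By Lemma \ref{free}, $\langle u',u\rangle$ is a nonzero scalar times a product of weights, so it does not vanish at $\gamma$. Divide the pairing by $\langle u',u\rangle$. By Proposition \ref{hw}(2), the result is $S$-valued and of degree $0$. Moreover, the submodule \eqref{jdef} consists of the vectors whose pairings with $\Delta'_\la(\cF)$ all lie in $t^kR$.

The pairing respects the decomposition of $\cF$, so we may replace $\cF$ by a simple summand $\cG$. This is a summand of some $\pH^j\cF_\varphi$, which is the complexification of a split perverse sheaf underlying an equivariant polarizable pure Hodge module \cite{Sa}. So Theorem \ref{HL} applies to $\cG$.

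Choose homogeneous bases $(a_i)$ of $\Delta_\la(\cG)$ and $(a'_i)$ of $\Delta'_\la(\cG)$. Since every $g_d$ is square, we may assume that $a_i$ and $a'_i$ have the same degree $k_i$. Vectors of opposite parity are orthogonal. For vectors of equal parity, homogeneity shows that the image of the Gram entry $g_{ji}$ in $R$ is
\[t^{(k_i+k_j)/2}\big(g_{ji}(\gamma)+O(t)\big).\]
All the minors $\det g_d(\gamma)$ are nonzero, by Theorem \ref{HL} and homogeneity. We can therefore orthogonalize by increasing degree. This adds to $a_i$ an $R$-linear combination of the vectors $t^{(k_i-k_j)/2}a_j$ with $k_j<k_i$ of the same parity, and similarly for $a'_i$. The bases are unchanged modulo $t$.

The new Gram matrix is block diagonal, and its block in degree $k$ is $t^k$ times an invertible matrix. So $J^k$ is spanned by the images of the $a_i$ with $k_i\geq k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
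Apply Theorem \ref{main} to the dominant chamber and $\cF=\bigoplus_\gmu\cF_\gmu$. By Corollary \ref{weyl}, Proposition \ref{compare} and \eqref{jdef}, the two Jantzen filtrations agree. For $e>2$, the basic algebra of the cyclotomic quiver Schur algebra is Koszul (\cite{Mak}, \cite[Theorem E]{SW}), hence generated in degrees $0$ and $1$. The Weyl module is generated in degree $0$, so its grading filtration is its radical filtration.
\end{proof}

\begin{remark}\label{generic}
{\rm The proof only needs the direction to be regular and to avoid the zeros of finitely many minors $\det g_d$. So the conclusion holds on a dense Zariski-open set of complex directions. The content of Theorem \ref{HL} is that this set contains the whole chamber.}
\end{remark}

\subsection{Other chambers and canonical bases}
Let $\vartheta\in C$. The loadings in $\ft_\R\times\{\vartheta\}$ on which no root or weight vanishes define finitely many flag data. Let $\cF^\vartheta$ be the sum of their sheaves. The Ext algebra of $\cF^\vartheta$ is the weighted KLR algebra \cite[\S4]{We1}, deformed over $S$; the deformation is handled as in Lemma \ref{basic}. Positions of strands and weightings in \cite{We2} are the negatives of our coordinates. This sign does not affect the set $\C^\times\cdot C$.

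We use the following results of Webster about the steadied quotient $T^\vartheta$ of this algebra.
\begin{enumerate}
\item[(W1)] \cite[\S\S2 and 4]{We2} The algebra $T^\vartheta$ is graded cellular over $S$. Its standard module $W^\vartheta(\la)$ is generated by a weight space of rank one, in degree $0$, for the loading $\mathbf i_\la=\sigma(\vartheta)+\varepsilon\xi$ with $\xi_{(i,j,a)}=-(i+j)$. Over $K$ this module is simple. Its weight spaces for the Schur data with singleton blocks in component $\ell$ form the Specht module of $\la$.
\item[(W2)] \cite[Theorem B]{We2} For $e<\infty$ and $\vartheta=\pm\gamma_{\mathbf s}$ (the Uglov weightings), the graded decomposition numbers of $T^\vartheta$ are the coefficients of Uglov's canonical basis.
\item[(W3)] \cite[Theorems 2.3 and 3.9, and \S4]{We2} For the Uglov weighting with $k=1/e$, the modules over $T^\vartheta\otimes_S\hat S$ form a highest weight category equivalent to the deformed Cherednik category $\cO$ with Hecke parameters $\sq,\sQ_1,\dots,\sQ_\ell$.
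\end{enumerate}
The vector $\gamma_{\mathbf s}$ is always regular. Indeed, if $e$ divides $s_a-s_b+k$, then the value $\ell(s_a-s_b+k)+e(b-a)$ of $z_a-z_b+kh$ is not divisible by $e\ell$ for $a\neq b$.

\begin{proof}[Proof of Theorem \ref{C}]
Over $K$, the modules $W^\vartheta(\la)$ and $\Delta_\la(\cF^\vartheta)$ are simple, and they have the same nonzero truncation, namely the Specht module. So they are isomorphic over $K$. In particular, $\Delta_\la(\cF_{\mathbf i_\la})$ has rank one.

We can perturb $\xi$ to have distinct coordinates without changing the datum $\mathbf i_\la$. So $\mathbf i_\la$ is a highest weight, by Proposition \ref{hw}(1). Both modules are generated by this weight space, so
\begin{equation}\label{cell}
W^\vartheta(\la)\cong\Delta_\la(\cF^\vartheta)
\end{equation}
as graded modules. Theorem \ref{main} now gives the first claim.

Multiplying the Cherednik parameters by $1+t$ moves the Hecke parameters in the direction $2\pi i(k,h_1,\dots,h_\ell)$, which is a multiple of $\gamma_{\mathbf s}$. The Jantzen filtration is defined by the canonical map from a standard to a costandard module over $R$, so the equivalence (W3) preserves it. The multiplicities are given by (W2).
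\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
For $\gamma_{\mathbf s}$ we have $h=\ell$ and $z_a-z_{a+1}\geq\ell n+e>(n-1)h$. So $\gamma_{\mathbf s}$ lies in the dominant chamber $C$. Completing the local ring does not change the Jantzen filtration. By Theorem \ref{A} and Corollary \ref{weyl}, the Jantzen multiplicities are the polynomials $d^C_{\la\mu}(v)$ of \eqref{dC}. By \eqref{cell}, these are also the graded decomposition numbers of $T^\vartheta$ for $\vartheta=\gamma_{\mathbf s}$. Now apply (W2).
\end{proof}

\subsection{An example}

\begin{proof}[Proof of Theorem \ref{D}]
Here a direction is regular when $z_1,\dots,z_4$ are distinct. For example, $(z_1,\dots,z_4)=(3,0,2,1)$ satisfies the hypothesis. Let
\[\la=((1),(1),\emptyset,\emptyset),\qquad\mu=(\emptyset,(1),\emptyset,(1)),\qquad p(X)=(X-\sQ_3)(X-\sQ_4).\]
Then $m_\la=(X_1-\sQ_2)p(X_1)p(X_2)$ and $m_\mu=p(X_1)$. The Specht module over $R$ has the basis $w_1=m_\la$, $w_2=T_1w_1$, with
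\[X_1w_1=\sQ_1w_1,\qquad X_2w_1=\sQ_2w_1,\qquad X_2w_2=\sQ_1w_2+(\sq-1)\sQ_2w_1.\]
The central element $p(X_1)p(X_2)$ acts by $\varpi=p(\sQ_1)p(\sQ_2)$.

The Specht form $\langle-,-\rangle_{\mathrm{Sp}}$ satisfies $\langle w_1,w_1\rangle_{\mathrm{Sp}}=(\sQ_1-\sQ_2)\varpi$. Since $X_2$ is self-adjoint, $\langle w_1,w_2\rangle_{\mathrm{Sp}}=-(\sq-1)\sQ_2\varpi$. Since $T_1$ is self-adjoint, $\langle w_2,w_2\rangle_{\mathrm{Sp}}\in\varpi R$. So the form $\varpi^{-1}\langle-,-\rangle_{\mathrm{Sp}}$ is unimodular.

Both fillings of $\la$ of type $\mu$ are semistandard. So the inclusion $m_\mu\fH\subset\fH$ identifies $1_\mu W_R(\la)$ with the whole Specht module. This inclusion is adjoint to multiplication by $m_\mu$, so the form on $1_\mu W_R(\la)$ satisfies $\langle m_\mu w,w'\rangle=\langle w,w'\rangle_{\mathrm{Sp}}$. That is,
\[\langle w,w'\rangle=\varpi^{-1}\langle p(X_2)w,w'\rangle_{\mathrm{Sp}}.\]
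Its elementary divisors are therefore those of
\[p(X_2)=\begin{pmatrix}p(\sQ_2)&(\sq-1)\sQ_2(\sQ_1+\sQ_2-\sQ_3-\sQ_4)\\0&p(\sQ_1)\end{pmatrix}.\]
For a regular direction, both diagonal entries have valuation $2$. So the elementary divisors are $t,t^3$ if $z_1+z_2\neq z_3+z_4$, and $t^2,t^2$ otherwise.

Dominant directions are of the first kind, so $1_\mu\rad^3W(\la)\neq0$ by Theorem \ref{A}. For a direction of the second kind, $1_\mu J^3W(\la)=0$. If all the Jantzen layers were semisimple, we would have $\rad^3W(\la)\subset J^3W(\la)$, which is a contradiction.
\end{proof}

\end{document}
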